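\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\TT}{\mathfrak{T}}
\newcommand{\Hh}{\mathfrak{H}}
\newcommand{\Mp}{M^{\psi}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
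\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem{assumptionX}{Assumption}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\title{Borel stability for Chow rings of Siegel modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the stable rational motivic cohomology of the moduli space of principally polarized abelian varieties is independent of the level, in every characteristic. Combining this with $p$-adic period domains, we show that over $\overline{\FF}_p$ the stable Chow ring is the polynomial ring on the odd $\lambda$ classes and the stable higher Chow groups vanish.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:introduction}

Borel \cite{Borel} computed the rational cohomology of $\Sp_{2g}(\Z)$ in degrees that are small compared with $g$. It is a polynomial ring with one generator in each of the degrees $2,6,10,\ldots$, and it is unchanged when one passes to the congruence subgroup $\Sp_{2g}(\Z,N\Z)$. Building on Charney \cite{Charney} and Putman \cite{Putman}, Cohen \cite{Cohen} proved the second assertion, \emph{Borel stability}, algebraically and for a large class of rings. Over $\Z$ these groups are the fundamental groups of moduli spaces of abelian varieties, and Borel's generators are classes of algebraic cycles. Both assertions therefore make sense for cycles modulo rational equivalence. We prove stable forms of both: the second over every algebraically closed field, and the first over $\overline{\FF}_p$. All Chow groups and motives have rational coefficients.

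\begin{definition*}
Let $F$ be an algebraically closed field with a chosen primitive $N$th root of unity. Let $\A_g[N]$ be the moduli space over $F$ of principally polarized abelian varieties of dimension $g$ with a symplectic basis of the $N$-torsion, and put $\A_g=\A_g[1]$. A point $E$ of $\A_1[N]$ defines
$$\sigma:\A_g[N]\rightarrow\A_{g+1}[N],\qquad A\mapsto A\times E.$$
Pullback along a power of $\sigma$ is called \emph{restriction}. We write $\HH^{i,j}(X)=\CH^j(X,2j-i)$ for motivic cohomology, so that $\HH^{2j,j}(X)=\CH^j(X)$.
\end{definition*}

Our first result is Theorem \ref{theorem:level}.

\begin{theorem*}[Borel stability for motivic cohomology]
There is an integer $r$, depending only on $N$, such that for all $g\geq1$ every class in $\HH^{i,j}(\A_{g+r}[N])$ restricts to a class on $\A_g[N]$ that is pulled back from $\A_g$. If $F=\overline{\FF}_p$, one can take $r=1$. In particular,
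$$\varprojlim_g \HH^{i,j}(\A_g)\xrightarrow{\ \cong\ }\varprojlim_g \HH^{i,j}(\A_g[N]).$$
\end{theorem*}

\begin{definition*}
Let $\lambda_i\in\CH^i(\A_g[N])$ be the Chern classes of the Hodge bundle $\mathbb{E}$. The \emph{tautological ring} $R^*_g$ is the subring that they generate.
\end{definition*}

This ring was introduced by van der Geer \cite{vdG}, who determined it in every characteristic. It injects into cohomology, and in degrees less than $g$ it agrees with $\Q[\lambda_1,\lambda_3,\lambda_5,\ldots]$, which is Borel's ring. It is not the whole Chow ring in general: Canning, Oprea and Pandharipande \cite{COP} showed that $[\A_1\times\A_5]$ is not tautological. Our main result, Theorem \ref{theorem:main}, says that over $\overline{\FF}_p$ nothing else survives stabilization.

\begin{theorem*}[The stable Chow ring]
Let $F=\overline{\FF}_p$, let $N$ be prime to $p$, and let $g\geq1$ and $G\geq1200g^4$. The image of the restriction map
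$$\HH^{i,j}(\A_G[N])\rightarrow\HH^{i,j}(\A_g[N])$$
is $R^j_g$ if $i=2j$, and is zero otherwise. Consequently, taking limits degree by degree,
$$\varprojlim_g\CH^*(\A_g[N])=\Q[\lambda_1,\lambda_3,\lambda_5,\ldots],$$
and $\varprojlim_g\CH^j(\A_g[N],m)=0$ for $m>0$.
\end{theorem*}

As far as we know, $\varprojlim_g\CH^j(\A_g)$ had not been computed for any $j\geq2$ over any field. The answer is the one predicted by Borel's theorem together with the conjectures of Tate, Beilinson and Parshin on cycles over finite fields. (A recent preprint \cite{Sun} announces those conjectures. We have not checked it and make no use of it.) Two things are not proved here. We do not show that restriction is injective in any range, so the individual groups $\CH^j(\A_g)$ remain undetermined. And in characteristic zero we obtain only the independence of the level.

The usual machine for homological stability has no evident analogue for cycles. A general abelian variety has no elliptic factor to split off, and $\A_g$ is of general type for large $g$. One step of the argument of Charney and Cohen does survive, however. Elementary matrices act trivially on the image of stabilization, because they lie in unipotent groups whose rational homology does not see the level \cite[Assumption 3]{Cohen}. Geometrically, these unipotent groups act on a boundary divisor by torsion translations, which are invisible to motives. This gives the first theorem, and shows more generally that stable classes are invariant under isogenies in characteristic zero. For ordinary cohomology, compare Calegari and Emerton \cite{CE}.

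For the second theorem we use that Frobenius is an isogeny and that, as in the work of Soul\'e \cite{Soule}, it multiplies $\HH^{i,j}$ by $q^j$. Over a $p$-adic field, an abelian variety with good reduction is determined up to isogeny by its reduction and its Hodge filtration, and the latter ranges over the \emph{admissible} Lagrangians in de Rham homology. We show that after adding enough supersingular factors the inadmissible Lagrangians have large codimension. By general position, a stable class then extends over a whole Lagrangian Grassmann bundle. It is therefore a polynomial in the $\lambda_i$ with Frobenius-invariant coefficients, and such coefficients are constants. The same argument reproves Borel's computation for $\Sp_{2g}(\Z)$ without harmonic or automorphic forms (Corollary \ref{corollary:Borel}).

\medskip\noindent\textbf{Outline.} In \S\ref{section:motives} we collect the facts about algebraic and rigid analytic motives that we need. In \S\ref{section:frobenius} we prove an abstract criterion for the image of a pullback map to consist of polynomials in Chern classes. Independence of the level is proved in \S\ref{section:congruence}. In \S\ref{section:periods} we use it, together with period domains, to check the assumptions of the criterion. The stable Chow ring is computed in \S\ref{section:stable}.

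\section{Motives}
\label{section:motives}

Throughout, $k=\overline{\FF}_p$, $W=W(k)$ and $C=\CC_p$. For an algebraically closed field $F$, let $\DM(F)$ be the stable $\infty$-category of rational motives; see \cite{MVW,CD}. A smooth variety $X$ has a covariant motive $M(X)$, and $\HH^{i,j}(X)=\Hom(M(X),\Q(j)[i])$. We use the same letter for a morphism of varieties and the induced morphism of motives, and we write $M\la a\ra=M(a)[2a]$. A class $x\in\CH^a(X)$ defines a cap product $x\cap:M(X)\rightarrow M(X)\la a\ra$. For $I\subset\{1,\ldots,g\}$ we put $|I|=\sum_{i\in I}i$, and we write $c_I=\prod_{i\in I}c_i$ for the corresponding product of Chern classes.

\begin{lemma}
\label{lemma:facts}
All varieties below are smooth and quasi-projective.
\begin{enumerate}
\item[(a)] If $X$ is connected, then $\HH^{i,0}(X)$ is $\Q$ for $i=0$ and is zero otherwise. Extension of the algebraically closed ground field is injective on $\HH^{i,j}(X)$ and on $\Hom(M(X),M(Y))$.
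\item[(b)] If $Y\rightarrow X$ is a finite \'etale cover, then $M(Y)\rightarrow M(X)$ is a split epimorphism. If the cover is Galois, then $M(X)$ is the object of coinvariants of $M(Y)$.
\item[(c)] Let $X/k$ be defined over $\FF_q$, with $k$-linear Frobenius $\Phi$. If $x\in\HH^{i,j}(X)$ is defined over $\FF_{q^e}$, then $(\Phi^e)^*x=q^{ej}x$. Every class is defined over some $\FF_{q^e}$.
\item[(d)] Let $\mathrm{pr}:\LG(\DD)\rightarrow X$ be the Lagrangian Grassmann bundle of a symplectic bundle of rank $2g$, with universal Lagrangian $L$. The maps $\mathrm{pr}\circ(c_I(L)\cap)$ give an isomorphism $M(\LG(\DD))\cong\bigoplus_I M(X)\la|I|\ra$.
\item[(e)] Let $Z\rightarrow X$ be an abelian scheme of relative dimension $g$ over a connected base, with zero section $e$. Translation by a torsion section is the identity of $M(Z)$. If $\mathcal{L}$ is a symmetric, relatively ample line bundle that is trivial along $e$, then $c_1(\mathcal{L})^g$ is a nonzero multiple of $[e]$.
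\item[(f)] Let $Y$ be a connected affine curve with first Betti number $b_1(Y)$, and let $v:\Q\rightarrow M(Y)$ have degree zero. Then $v^{\otimes r}=0$ for $r>b_1(Y)$. If $F=k$, then $v=0$.
\end{enumerate}
\end{lemma}

These facts are standard. For (a) and (b) see \cite{MVW,CD}, and for (c) see \cite{Soule,GL}. Part (d) is the Leray--Hirsch theorem for a Zariski locally trivial bundle with cellular fibre. Part (e) follows from the decomposition of Deninger and Murre \cite{DMu}. Indeed, multiplication by $n\neq0$ is an automorphism of $M(Z)$, and the Fourier transform identifies the $n^{2g}$-eigenspace of $[n]^*$ on $\CH^g(Z)$ with $\CH^0(Z)$. In (f), the class $v$ factors through the reduced motive of $Y$, whose $r$th symmetric power vanishes for $r>b_1(Y)$ \cite{Kimura,Mazza}. The group of such classes is $J(F)\otimes\Q$ for a generalized Jacobian $J$, and $J(k)$ is torsion.

For $N\leq2$ the space $\A_g[N]$ is a stack. Its motivic cohomology is the subspace of invariants in that of any Galois cover $\A_g[N']$ with $N'\geq3$.

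\begin{definition*}
Let $Z$ be a smooth divisor in a smooth variety $Y$. Its \emph{link} is the homotopy fibre product
$$\Lk(Z)=M(Z)\times_{M(Y)}M(Y\setminus Z).$$
\end{definition*}

This is the motivic punctured tubular neighbourhood of \cite{Levine,DDO}. It is functorial for maps of pairs that send complements to complements. By the Gysin triangle there is an exact triangle
\begin{equation}
\label{eq:link}
M(Z)\la1\ra[-1]\rightarrow\Lk(Z)\rightarrow M(Z)\xrightarrow{\ c_1(\mathcal{N})\cap\ }M(Z)\la1\ra,
\end{equation}
where $\mathcal{N}$ is the normal bundle, and this triangle is natural for transverse maps. A finite map of curves induces isomorphisms on links of points, since on $\Q\la1\ra$ it is multiplication by the ramification index.

\medskip\noindent\textbf{Rigid analytic motives.} Let $K\supset C$ be a complete algebraically closed field with $|K^\times|=p^{\Q}$ and residue field $\kappa$. Ayoub \cite{Ayoub} constructed a category of motives of smooth rigid varieties over $K$; see also \cite{AGV}. It has a symmetric monoidal nearby cycles functor $\Psi$ to $\DM(\kappa)$, which is a left inverse of the generic fibre functor \cite{BGV}. We write $\Mp(Y)\in\DM(\kappa)$ for the image under $\Psi$ of the motive of $Y$. We need only the following properties.
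\begin{enumerate}
\item[(R1)] The functor $\Mp$ takes products to tensor products. It extends to an exact functor on bounded complexes of \'etale sheaves of $\Q$-vector spaces, sending $\Q[Y]$ to $\Mp(Y)$. If $\mathbb{B}$ is the closed unit disc, then $\Mp(Y\times\mathbb{B})=\Mp(Y)$. In particular $\Mp$ inverts torsors under vector bundles.
\item[(R2)] If $Y$ is the generic fibre of a smooth formal $\mathcal{O}_K$-scheme $\mathfrak{Y}$, then $\Mp(Y)=M(\mathfrak{Y}_\kappa)$, naturally in $\mathfrak{Y}$.
\item[(R3)] There is an exact symmetric monoidal functor $\spe:\DM(K)\rightarrow\DM(\kappa)$ with $\spe M(X)=\Mp(X^{\mathrm{an}})$.
\item[(R4)] Let $X$ be the complement of a relative strict normal crossings divisor in a smooth proper $\mathcal{O}_K$-scheme. Then the inclusion in $X_K^{\mathrm{an}}$ of the generic fibre of the completion of $X$ induces an isomorphism $M(X_\kappa)\cong\spe M(X_K)$.
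\item[(R5)] A vector bundle on $Y$ has Chern classes in $\Hom(\Mp(Y),\Q\la i\ra)$, compatible with pullback. If the bundle extends to a model $\mathfrak{Y}$ as in (R2), these are the Chern classes of its special fibre.
\end{enumerate}
Property (R4) is clear for proper $X$, and follows in general by removing the boundary components one at a time and comparing Gysin triangles. It applies to $\A_g[N]$, for $N\geq3$ prime to $p$, by \cite{FC}. The classes in (R5) are pulled back from $\spe M(B\GL_g)=M(B\GL_{g,\kappa})$.

\section{Frobenius}
\label{section:frobenius}

We first isolate the formal part of the argument. Let $X$ be a smooth connected quasi-projective variety over $k$ and $\mathbb{E}$ a bundle of rank $g$ on $X$, both defined over $\FF_q$. Put $\lambda_I=c_I(\mathbb{E})$, and let $f:X\rightarrow Y$ be a morphism to a smooth variety. With $K$ and $\kappa$ as above, suppose that we are given:
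\begin{itemize}
\item a smooth affine formal $\mathcal{O}_K$-scheme $\TT$ with generic fibre $T$, and a map $\pi:\TT_\kappa\rightarrow X_\kappa$;
\item a symplectic bundle $\DD$ of rank $2g$ on $\TT$, and with it the rigid variety $P\rightarrow T$ of pairs $(L,L')$ of complementary Lagrangians in $\DD|_T$;
\item a smooth rigid variety $U$;
\item for each $m\geq0$, a section $z_m:T\rightarrow P$ and a morphism $u_m:T\rightarrow U$.
\end{itemize}

\begin{theorem}
\label{theorem:criterion}
Assume:
\begin{enumerate}
\item[1.] $\pi$ is a torsor under a vector bundle, and $z_m^*L$ is isomorphic to the generic fibre of a bundle on $\TT$ with special fibre $(\Phi^m\pi)^*\mathbb{E}$;
\item[2.] there is a morphism $\eta:\Mp(U)\rightarrow M(Y_\kappa)$ with $\eta\circ u_m=f\circ\Phi^m\circ\pi$ for all $m$;
\item[3.] there is a morphism $h:P\rightarrow U$ such that, for each $m$, the maps $u_m$ and $h\circ z_m$ are the values at $0$ and $1$ of a morphism $T\times\mathbb{B}\rightarrow U$.
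\end{enumerate}
Then there are morphisms $\theta_I:M(X_\kappa)\la|I|\ra\rightarrow M(Y_\kappa)$ such that
\begin{equation}
\label{eq:relation}
f\circ\Phi^m=\sum_{I\subset\{1,\ldots,g\}}q^{m|I|}\,\theta_I\circ(\lambda_I\cap)\qquad\text{for all }m\geq0.
\end{equation}
Moreover, the image of $f^*:\HH^{i,j}(Y)\rightarrow\HH^{i,j}(X)$ is zero if $i\neq2j$, and lies in the span of the $\lambda_I$ if $i=2j$.
\end{theorem}

\begin{proof}
\emph{The relation.} Forgetting $L'$ makes $P$ a torsor under a vector bundle over the generic fibre of $\LG(\DD)$. By (R1), (R2), Lemma \ref{lemma:facts}(d) and assumption 1, the maps $\pi\circ\mathrm{pr}\circ(c_I(L)\cap)$ give an isomorphism
$$\Mp(P)\cong\bigoplus_IM(X_\kappa)\la|I|\ra.$$
Let the $\theta_I$ be the components of $\eta\circ h$. By (R5) and Lemma \ref{lemma:facts}(c),
$$z_m^*c_I(L)=\pi^*(\Phi^m)^*\lambda_I=q^{m|I|}\pi^*\lambda_I.$$
Since $z_m$ is a section, the projection formula shows that its $I$th component is $q^{m|I|}(\lambda_I\cap)\circ\pi$. On the other hand, assumptions 2 and 3 give
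$$\eta\circ h\circ z_m=\eta\circ u_m=f\circ\Phi^m\circ\pi.$$
Cancelling the isomorphism $\pi$ gives \eqref{eq:relation}.

\emph{The image.} Let $y\in\HH^{i,j}(Y)$, and suppose that $x=f^*y$ is defined over $\FF_{q^e}$. For $a\in\Z$ put
$$\beta_a=\sum_{|I|=a}\lambda_I\cdot\theta_I^*y,\qquad\text{where }\theta_I^*y\in\HH^{i-2a,j-a}(X_\kappa).$$
Equation \eqref{eq:relation} gives $q^{emj}x=\sum_aq^{ema}\beta_a$ on $X_\kappa$ for all $m\geq0$. The numbers $q^{ea}$ are distinct, so a Vandermonde determinant shows that $x=\beta_j$. The coefficients of $\beta_j$ lie in $\HH^{i-2j,0}(X_\kappa)$, which is $\Q$ if $i=2j$ and zero otherwise. By Lemma \ref{lemma:facts}(a), the resulting identity already holds over $k$.
\end{proof}

\section{Congruence subgroups of symplectic groups}
\label{section:congruence}

Until Theorem \ref{theorem:level} the ground field is $\CC$. For a neat congruence subgroup $\Gamma\subset\Sp_{2g}(\Q)$, the quotient $X_\Gamma=\Gamma\backslash\Hh_g$ of Siegel space is a smooth quasi-projective variety, and the maps between such quotients used below are algebraic. We begin by stabilizing with a cusp in place of an elliptic curve.

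\begin{definition*}
Let $\Delta\subset\SL_2(\Q)$ be a neat congruence subgroup and $y$ a cusp of $X_\Delta$. By \eqref{eq:link}, the link of $y$ in $X_\Delta\cup\{y\}$ is a split extension of $\Q$ by $\Q\la1\ra[-1]$. The \emph{loop} at $y$ is the composite
$$\ell_y:\Q\la1\ra[-1]\rightarrow\Lk(y)\rightarrow M(X_\Delta).$$
A \emph{cuspidal class} is a composite $t:\Q\rightarrow\Lk(y)\rightarrow M(X_\Delta)$ in which the first map is a splitting.
\end{definition*}

\begin{theorem}
\label{theorem:cusp}
Let $g\geq1$. Let $\Gamma$, $\Delta$ and $\Gamma'$ be neat congruence subgroups of $\Sp_{2g}(\Q)$, $\SL_2(\Q)$ and $\Sp_{2g+2}(\Q)$. For $\gamma\in\Sp_{2g+2}(\Q)$ with $\gamma(\Gamma\times\Delta)\gamma^{-1}\subset\Gamma'$, let $\mu_\gamma:X_\Gamma\times X_\Delta\rightarrow X_{\Gamma'}$ be induced by $(\tau,w)\mapsto\gamma\cdot\diag(\tau,w)$. Then the morphism
$$\mu_\gamma\circ(1\otimes t):M(X_\Gamma)\rightarrow M(X_{\Gamma'})$$
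depends neither on $\gamma$ nor on the cuspidal class $t$.
\end{theorem}

\begin{proof}
We may replace the three groups by smaller ones at any time. Indeed, shrinking $\Gamma$ amounts to composing with a split epimorphism, while loops (up to a nonzero scalar) and cuspidal classes lift to finite covers of $X_\Delta$.

\emph{The boundary divisor.} Suppose that the three groups are the principal congruence subgroups of one level $m\geq3$. Write a point of $\Hh_{g+1}$ in blocks as $(\tau,z,w)\in\Hh_g\times\CC^g\times\Hh_1$. Mumford's partial compactification \cite{Mumford,FC} adjoins to $X_{\Gamma'}$ a smooth divisor $Z$ with local equation $e^{2\pi iw/m}=0$. This divisor is the abelian scheme over $X_\Gamma$ with fibres $\CC^g/m(\Z^g+\tau\Z^g)$, and the dual of its normal bundle $\mathcal{N}$ is relatively ample. The involution $z\mapsto-z$ shows that $\mathcal{N}$ is symmetric.

The map $\mu_1$ extends to $X_\Gamma\times(X_\Delta\cup\{\infty\})$. The extension is transverse to $Z$, and its restriction to $X_\Gamma\times\{\infty\}$ is the zero section $e$. In particular $e^*\mathcal{N}$ is trivial, and the restriction of $\mu_1$ to $M(X_\Gamma)\otimes\Lk(\infty)$ factors as
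\begin{equation}
\label{eq:factor}
M(X_\Gamma)\otimes\Lk(\infty)\rightarrow\Lk(Z)\rightarrow M(X_{\Gamma'}).
\end{equation}

\emph{Independence of $t$.} After conjugating $\Gamma'$ we may take $\gamma=1$. By the theorem of Manin and Drinfeld \cite{Drinfeld}, any two cusps have the same class in the rational Chow group of the compactified curve. By the Gysin triangle, the difference of two cuspidal classes therefore factors through the sum of the loops. So it suffices to show that $\mu_1\circ(1\otimes\ell_y)=0$ for each cusp $y$.

Conjugating by $\SL_2(\Q)$ and shrinking, we may assume that $y=\infty$ and that the groups are principal of level $m$. By \eqref{eq:factor} and the naturality of \eqref{eq:link}, our morphism factors through the composite
$$M(X_\Gamma)\la1\ra[-1]\xrightarrow{\ e\ }M(Z)\la1\ra[-1]\rightarrow\Lk(Z).$$
Up to a twist, $e$ is the Gysin pullback $M(X_\Gamma)\la g\ra\rightarrow M(Z)$ followed by $[e]\cap$. By Lemma \ref{lemma:facts}(e), the class $[e]$ is a multiple of $c_1(\mathcal{N})^g$. Since $g\geq1$, the map $e:M(X_\Gamma)\la1\ra\rightarrow M(Z)\la1\ra$ factors through $c_1(\mathcal{N})\cap$. The composite therefore vanishes by \eqref{eq:link}.

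\emph{Independence of $\gamma$.} Let $S$ be the set of $\gamma$ such that $\mu_\gamma\circ(1\otimes t)=\mu_1\circ(1\otimes t)$ for all triples of groups for which both sides are defined. It is closed under multiplication, since $\mu_{\gamma\gamma'}=\gamma\circ\mu_{\gamma'}$. It contains $1\times\SL_2(\Q)$ by the previous step, because this group carries cuspidal classes to cuspidal classes.

Let $H$ be the unipotent radical of the stabilizer of our boundary component, a Heisenberg group, and let $u\in H(\Z)$. At principal level $m$, the element $u$ is an automorphism of finite order of the pair $(X_{\Gamma'}\cup Z,Z)$. It acts on $Z$ by $z\mapsto z+\tau a+b$ with $a,b\in\Z^g$, which is translation by a torsion section. By Lemma \ref{lemma:facts}(e) it is the identity on the two terms on either side of $\Lk(Z)$ in \eqref{eq:link}. Hence $(u-1)^2=0$ on $\Lk(Z)$. A unipotent element of finite order in a $\Q$-algebra is trivial, so $u$ is the identity on $\Lk(Z)$. Taking $t$ at the cusp $\infty$ and using \eqref{eq:factor}, we get $u\in S$.

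The conjugates of $H(\Z)$ by the diagonal matrices of $\SL_2(\Q)$ exhaust $H(\Q)$. The Weyl element of $\SL_2(\Q)$ conjugates $H$ to the unipotent radical of the opposite parabolic subgroup. These two radicals generate $\Sp_{2g+2}(\Q)$, so $S$ is the whole group.
\end{proof}

Nilpotence lets us return from cusps to elliptic curves.

\begin{corollary}
\label{corollary:factor}
Let $g\geq1$, and let $\Gamma\subset\Gamma^+\subset\Sp_{2g}(\Q)$, $\Delta\subset\SL_2(\Q)$ and $\Gamma'\subset\Sp_{2g+2r}(\Q)$ be neat congruence subgroups with $\Gamma\times\Delta^r\subset\Gamma'$ and $r>b_1(X_\Delta)$. For any $w\in\Hh_1$, the morphism $M(X_\Gamma)\rightarrow M(X_{\Gamma'})$ induced by $\tau\mapsto\diag(\tau,w,\ldots,w)$ factors through $M(X_{\Gamma^+})$.
\end{corollary}

\begin{proof}
By Lemma \ref{lemma:facts}(b) we may assume that $\Gamma$ is normal in $\Gamma^+$, and it then suffices to prove invariance under each $\gamma\in\Gamma^+$. Our morphism is $\mu\circ(1\otimes[w]^{\otimes r})$, where $\mu:X_\Gamma\times X_\Delta^r\rightarrow X_{\Gamma'}$ is the block diagonal map. Write $[w]=t+v$ with $t$ cuspidal, and expand. The term $v^{\otimes r}$ vanishes by Lemma \ref{lemma:facts}(f).

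Every other term has $t$ in some position. After conjugating $\Gamma'$ by a permutation, we may assume that this is the last position. View $\gamma$ as an element of $\Sp_{2g+2r}(\Q)$, and put
$$\Gamma_1=\Sp_{2g+2r-2}(\Q)\cap\Gamma'\cap\gamma^{-1}\Gamma'\gamma.$$
This group contains $\Gamma\times\Delta^{r-1}$. Theorem \ref{theorem:cusp} for the triple $(\Gamma_1,\Delta,\Gamma')$, composed with $X_\Gamma\times X_\Delta^{r-1}\rightarrow X_{\Gamma_1}$, says that the term is invariant under $\gamma$.
\end{proof}

\begin{theorem}
\label{theorem:level}
Let $F$ be algebraically closed, let $N\geq3$ be invertible in $F$, and let $r>b_1(\A_1[N])$. If $F=k$, allow any $r\geq1$. Then for every $g\geq1$ the morphism
$$\sigma^r:M(\A_g[N])\rightarrow M(\A_{g+r}[N])$$
is invariant under $\Sp_{2g}(\Z/N)$. Hence every class in $\HH^{i,j}(\A_{g+r}[N])$ restricts to a class pulled back from $\A_g$.
\end{theorem}

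The case $N=2$ of the last assertion follows from the case $N=4$. The statement about limits in the introduction follows because pullback from $\A_g$ is injective.

\begin{proof}
For $x:\Q\rightarrow M(\A_1[N])$, let $\sigma_x:M(\A_g[N])\rightarrow M(\A_{g+1}[N])$ be $1\otimes x$ followed by the product map. We claim that there is a class $t$ of degree one such that $\sigma_t\circ\gamma=\sigma_t$ for all $g\geq1$ and all $\gamma\in\Sp_{2g}(\Z/N)$.

Over $\CC$, any cuspidal class has this property by Theorem \ref{theorem:cusp}. We may choose it to be defined over $\overline{\Q}$, and the claim over $\overline{\Q}$ follows from Lemma \ref{lemma:facts}(a). Choosing an isomorphism $\CC\cong C$ and applying $\spe$, we get the claim over $k$ from (R3) and (R4). Base change gives it over every $F$.

Now write $[E]=t+v$ and expand $\sigma^r=(\sigma_t+\sigma_v)^r$. The word $\sigma_v^r$ vanishes by Lemma \ref{lemma:facts}(f). Every other word contains $\sigma_t$. It is invariant under $\gamma$ by the claim, because $\sigma_v\circ\gamma=(\gamma\times1)\circ\sigma_v$.
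\end{proof}

\section{Period domains}
\label{section:periods}

We now construct the data required by Theorem \ref{theorem:criterion}. The variety $U$ will be a family of $p$-adic period domains in the sense of Rapoport and Zink \cite{RZ}, and we start by bounding the size of its complement.

\begin{definition*}
For an extension $K\subset\Omega$ of complete algebraically closed fields containing $C$, let $\delta(\Omega/K)$ be the transcendence degree of the residue field extension plus $\dim_{\Q}|\Omega^\times|/|K^\times|$. If $x$ is an object defined over $\Omega$, let $K(x)$ be the smallest complete algebraically closed intermediate field over which it is defined.
\end{definition*}

The invariant $\delta$ is additive in towers and unchanged by tilting. If $x$ is an $\Omega$-point of an algebraic or rigid variety of dimension $a$ over $K$, then $\delta(K(x)/K)\leq a$ by Abhyankar's inequality.

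The Fargues--Fontaine curve of $K^\flat$ has a point $\infty$ with residue field $K$, and $\mathcal{O}(\infty)\cong\mathcal{O}(1)$. Every vector bundle on it is a direct sum of stable bundles $\mathcal{O}(\nu)$ with $\nu\in\Q$, and slopes add under tensor products \cite{FF}. Over an extension $\Omega$, the space of sections of $\mathcal{O}(\nu)$ is zero if $\nu<0$ and is $\Q_p$ if $\nu=0$. If $0<\nu=a/b\leq1$ in lowest terms, it is $\mathfrak{m}_{\Omega^\flat}^{\,\oplus a}$, as a set and functorially in $\Omega$ \cite[Proposition II.2.5]{FS}. So if $\cF$ is defined over $K$ and has slopes in $[0,1]$, every section $\xi$ of $\cF$ over $\Omega$ satisfies
\begin{equation}
\label{eq:sections}
\delta(K(\xi)/K)\leq\deg\cF.
\end{equation}
If instead $\cF$ has slopes $\leq0$, all of its sections are defined over $K$. We call a nonzero bundle \emph{positive} if its slopes are positive. A nonzero quotient bundle of a positive bundle is positive, and so is a bundle that contains a positive subsheaf of the same rank.

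\begin{definition*}
Let $\EE$ be a bundle of rank $2n$ with a perfect alternating pairing with values in $\mathcal{O}(1)$. For a subspace $V$ of the fibre $\EE_\infty$, put
$$\EE(V)=\ker(\EE\rightarrow\EE_\infty/V).$$
Then $\deg\EE(V)=\dim V-n$ and $\EE(V)^\vee\cong\EE(V^\perp)$. A Lagrangian $L\subset\EE_\infty$ is \emph{admissible} if $\EE(L)$ is a trivial bundle.
\end{definition*}

For semistable bundles, dimension formulas for such loci go back to Caraiani and Scholze \cite{CS}. We need an estimate that tolerates an arbitrary summand of small rank.

\begin{lemma}
\label{lemma:codimension}
Let $\EE=\EE_1\oplus\EE_2$ be as above and defined over $K$, where $\EE_1$ has rank $2g$ and slopes in $[0,1]$, and $\EE_2=\mathcal{O}(1/2)^{\oplus s}$. Thus $n=g+s$. Let $c\geq1$, and suppose that $s\geq c(g+2c+1)$. Then every inadmissible Lagrangian $L$ over an extension of $K$ satisfies
$$\delta(K(L)/K)\leq\binom{n+1}{2}-c.$$
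\end{lemma}

\begin{proof}
The Lagrangians containing a given isotropic subspace of dimension $v$ form a variety of dimension $\binom{n-v+1}{2}$. We distinguish two cases.

\emph{Case 1: over some extension of $K(L)$ there is a subspace $V\subset L$ with $\dim V<c$ such that $\EE(V)$ has a positive subsheaf $\cF$.} Replace $V$ by the image of $\cF$ in $\EE_\infty$, and let $v=\dim V$. We have $v\geq1$, because $\EE\otimes\mathcal{O}(-\infty)$ has slopes $\leq0$. Let $\cF_2$ be the image of $\cF$ in $\EE_2$. Let $\widetilde{\cF}$ be its saturation in $\EE_2$, of rank $\rho$ and degree $e$. We claim that
\begin{equation}
\label{eq:rank}
\rho\leq2v\qquad\text{and}\qquad\rho-2e\leq v-1.
\end{equation}
This is clear if $\rho=0$. Otherwise $\cF_2$ is positive, so $e\geq\deg\cF_2\geq1$. Its image in the fibre at $\infty$ has some dimension $v_2\leq v$. The kernel of the map to the fibre is a subsheaf of $\mathcal{O}(-1/2)^{\oplus s}$, so $\deg\cF_2-v_2\leq-\rho/2$. This gives the first inequality. The cokernel of $\cF_2\rightarrow\widetilde{\cF}_\infty$ is a quotient of $\widetilde{\cF}/\cF_2$, so $\rho-v_2\leq e-\deg\cF_2\leq e-1$. This gives the second.

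The slopes of $\widetilde{\cF}$ lie in $(0,1/2]$. As an abstract bundle it is defined over $K$, and its inclusion in $\EE_2$ is a section of $\widetilde{\cF}^\vee\otimes\EE_2$. The latter bundle has slopes in $[0,1/2)$ and degree $s(\rho-2e)$. By \eqref{eq:sections} and \eqref{eq:rank}, the inclusion is defined over a field $K_1$ with $\delta(K_1/K)\leq s(v-1)$. Next, $V$ lies in $(\EE_1)_\infty\oplus\widetilde{\cF}_\infty$, which is defined over $K_1$ and has dimension at most $2g+2v$. So $\delta(K_1(V)/K_1)\leq v(2g+v)$. Finally $L$ contains $V$. Adding up,
\begin{align*}
\delta(K(L)/K)&\leq s(v-1)+v(2g+v)+\binom{n-v+1}{2}\\
&=\binom{n+1}{2}-s+vg+v^2+\binom{v}{2}\\
&\leq\binom{n+1}{2}-s+c(g+2c),
\end{align*}
which is at most $\binom{n+1}{2}-c$.

\emph{Case 2: there is no such subspace.} The bundle $\EE(L)$ has degree zero and is not trivial, so it has a summand $\mathcal{O}(\nu)$ with $0<\nu\leq1$. Over a large extension, choose sections $\xi_1,\ldots,\xi_c$ of this summand whose coordinates are successive Gauss points of discs. The fields $\Omega_i=K(L,\xi_1,\ldots,\xi_i)$ then satisfy $\delta(\Omega_{i+1}/\Omega_i)\geq1$, and so
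$$\delta(\Omega_c/K)\geq\delta(K(L)/K)+c.$$
We now count in the other order. Regard the $\xi_i$ as sections of $\EE$. Put $K_i=K(\xi_1,\ldots,\xi_i)$, and let $V_i\subset L$ be the span of $\xi_1(\infty),\ldots,\xi_i(\infty)$, which is defined over $K_i$.

For $i<c$ the bundle $\EE(V_i)$ has slopes $\leq0$, since we are not in Case 1. All of its sections are thus defined over $\Omega_i$, and $\xi_{i+1}$ is not. Hence $\xi_{i+1}(\infty)\notin V_i$, and by induction $\dim V_i=i$ for $i\leq c$. Since $L\subset V_i^\perp$, the section $\xi_{i+1}$ lies in $\EE(V_i^\perp)\cong\EE(V_i)^\vee$. This bundle has slopes in $[0,1]$ and degree $n-i$, so $\delta(K_{i+1}/K_i)\leq n-i$ by \eqref{eq:sections}. As $\Omega_c=K_c(L)$ and $L\supset V_c$, we get
$$\delta(\Omega_c/K)\leq\sum_{i=0}^{c-1}(n-i)+\binom{n-c+1}{2}=\binom{n+1}{2}.$$
Comparing the two counts proves the lemma.
\end{proof}

We can now prove the central statement. Given $g\geq1$, put
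$$d=\binom{g+1}{2},\qquad c=4d+2,\qquad s=c(g+2c+1),\qquad n=g+s,\qquad G_0=13n+12.$$
Then $c\leq6g^2$ and $n\leq85g^4$, so $G_0<1200g^4$.

\begin{theorem}
\label{theorem:periods}
Let $N\in\{3,4\}$ be prime to $p$, let $q=p^4$, and let $E$ be supersingular. Then the conclusions of Theorem \ref{theorem:criterion} hold for the Hodge bundle and the map
$$f=\sigma^{G_0-g}:\A_g[N]\rightarrow\A_{G_0}[N]$$
of varieties over $k$.
\end{theorem}

\begin{proof}
Lift $E$ and its level structure to $W$, so that $\sigma$ is defined over $W$. Fix an isomorphism $\CC\cong C$ compatible with the chosen roots of unity. We construct everything over $W$ or $C$, and then extend scalars to a field $K$ that will be chosen when we check assumption 3.

The variety $X=\A_g[N]$ is quasi-projective of dimension $d$. It has an affine morphism to $\mathbb{P}^d$, given by $d+1$ forms that vanish on the boundary of a projective closure and have no common zero on $X$. Following Jouanolou, pull back the affine variety of pairs consisting of a point of $\mathbb{P}^d$ and a hyperplane not containing it. This gives a torsor $\pi:T_0\rightarrow X$ under a vector bundle, with $T_0$ affine of dimension $2d$. Lift $T_0$ to a smooth affine formal $W$-scheme $\TT$, and let $T$ be its generic fibre over $C$.

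Since $T_0$ is affine and $\A_g[N]$ is smooth over $W$, each map $\Phi^m\pi$ lifts to $\TT$. Let $A_m$ be the resulting abelian scheme, and put
$$B_m=A_m\times E^s,\qquad\DD=\HH_1^{\mathrm{dR}}(A_0),\qquad\DD'=\HH_1^{\mathrm{dR}}(E^s).$$
We have $p^2\equiv1\bmod N$. So $p^{-2m}$ times the relative $q^m$-Frobenius is a quasi-isogeny $A_0\rightarrow A_m$ over $T_0$ that preserves the polarization and the level structure. By crystalline Dieudonn\'e theory it identifies $\HH_1^{\mathrm{dR}}(A_m)$ with $\DD$ over $T$. Let $L_m\subset\DD|_T$ be the Lagrangian that corresponds to the Hodge filtration of $A_m$, and let $L_E\subset\DD'$ be the Hodge filtration of $E^s$.

The rational covariant Dieudonn\'e module of $B_0$ modulo $p$ defines a bundle $\EE$ on the relative Fargues--Fontaine curve over $T$. Its fibre at $\infty$ is $\DD\oplus\DD'$. At each geometric point it has the form required in Lemma \ref{lemma:codimension}. Let
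$$U\subset\LG(\DD\oplus\DD')|_T$$
be the locus of admissible Lagrangians. It is open, and after fixing $\Z_p(1)\cong\Z_p$ the symplectic trivializations of $\EE(L)$ form a pro-\'etale $\Sp_{2n}(\Q_p)$-torsor $\widetilde{U}\rightarrow U$ \cite[Theorem III.2.4]{FS}. The modification along the Hodge filtration of an abelian scheme is the trivial bundle on its Tate module \cite{SW1}, so
\begin{equation}
\label{eq:Tate}
\EE(L_m\oplus L_E)=T_pB_m\otimes_{\Z_p}\mathcal{O}.
\end{equation}
Thus $L_m\oplus L_E$ defines a section $u_m:T\rightarrow U$. Since $T$ is affinoid, $L_m$ has a Lagrangian complement, and a choice of one gives a section $z_m:T\rightarrow P$. We now check the three assumptions.

\begin{assumptionX}
The map $\pi$ is a torsor under a vector bundle, and $z_m^*L$ has a model with special fibre $(\Phi^m\pi)^*\mathbb{E}$.
\end{assumptionX}

The polarization identifies $L_m$ with the generic fibre of the Hodge bundle of $A_m$, so this holds by construction.

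\begin{assumptionX}
There is a morphism $\eta:\Mp(U_K)\rightarrow M(\A_{G_0}[N]_\kappa)$ with $\eta\circ u_m=f\circ\Phi^m\circ\pi$.
\end{assumptionX}

A point of $U$ determines an abelian variety only up to isogeny. We remove the ambiguity using \S\ref{section:congruence} and the Bruhat--Tits building.

Let $\Lambda_0=\Z_p^{2n},\Lambda_1,\ldots,\Lambda_n$ be lattices representing the vertices of a chamber of the building of $\Sp_{2n}(\Q_p)$. For a nonempty subset $J\subset\{0,\ldots,n\}$, let $\KK_J\subset\Sp_{2n}(\Q_p)$ be the common stabilizer of the $\Lambda_j$ with $j\in J$. For $r\geq0$, let $X_J^r$ be the variety over $\CC\cong C$ attached to the neat congruence subgroup
$$\{\gamma\in\Sp_{2n+2r}(\Z[1/p]):\ \gamma\equiv1\bmod N,\ \gamma\text{ stabilizes }\Lambda_j\oplus\Z_p^{2r}\text{ for all }j\in J\}.$$
Thus $X^r_{\{0\}}=\A_{n+r}[N]_C$. There are finite \'etale maps $X_J^r\rightarrow X_{J'}^r$ for $J\supset J'$. They commute with the maps $\sigma:X_J^r\rightarrow X_J^{r+1}$ defined by a period of $E$. Form the homotopy colimit
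$$\mathcal{B}_r=\colim_JM(X_J^r)\in\DM(C).$$

\begin{lemma}
\label{lemma:building}
The morphism $\sigma^{12(n+1)}:M(X^0_{\{0\}})\rightarrow M(\A_{G_0}[N]_C)$ extends to a morphism $\rho:\mathcal{B}_0\rightarrow M(\A_{G_0}[N]_C)$.
\end{lemma}

\begin{proof}
Put $M_r=M(X^r_{\{0,\ldots,n\}})$ and $R=6(n+1)$. The map $M_r\rightarrow M(X_J^r)$ is a split epimorphism, so its fibre $Q_{r,J}$ is a direct summand of $M_r$. The curves $\A_1[3]$ and $\A_1[4]$ have first Betti numbers $3$ and $5$. By Corollary \ref{corollary:factor}, the map $\sigma^6:M_r\rightarrow M_{r+6}$ factors through $M(X_J^r)$. Hence $\sigma^6:Q_{r,J}\rightarrow Q_{r+6,J}$ is zero.

The poset of subsets $J$ is contractible, so the fibre of $\iota_r:M_r\rightarrow\mathcal{B}_r$ is $Q_r=\colim_JQ_{r,J}$. This object has a natural filtration with $n+1$ graded pieces, the $a$th being the sum of the $Q_{r,J}[a]$ over the subsets $J$ with $a+1$ elements. The map $\sigma^6$ is zero on each piece, so $\sigma^R:Q_r\rightarrow Q_{r+R}$ is zero.

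It follows that $\sigma^R:\mathcal{B}_0\rightarrow\mathcal{B}_R$ lifts to a morphism $\rho':\mathcal{B}_0\rightarrow M_R$. The difference $\rho'\iota_0-\sigma^R:M_0\rightarrow M_R$ is killed by $\iota_R$. It therefore factors through $Q_R$, and so it is killed by $\sigma^R$. Let $\rho$ be $\sigma^R\rho'$ followed by the projection $M_{2R}\rightarrow M(X^{2R}_{\{0\}})$. Then $\rho$ agrees with $\sigma^{2R}$ on $M_0$. It also does so on $M(X^0_{\{0\}})$, since $M_0\rightarrow M(X^0_{\{0\}})$ is a split epimorphism.
\end{proof}

To map $U$ to $\mathcal{B}_0$ we use Zhang's fibre product theorem \cite{Zhang}, which is a form of Serre--Tate theory. Let $\mathcal{S}^\circ$ be the good reduction locus of the Siegel variety for $\GSp_{2n}$, with level $N$ away from $p$ and infinite level at $p$. The theorem is a $\GSp_{2n}(\Q_p)$-equivariant isomorphism
$$\mathcal{S}^\circ\cong\mathrm{Igs}^\circ\times_{\mathrm{Bun}_{\GSp_{2n}}}\mathrm{Gr}_\mu.$$
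Here $\mathrm{Igs}^\circ$ is the stack of abelian schemes modulo $p$, with polarization and level structure, up to quasi-isogeny. A point of the right side consists of such an abelian scheme, a Lagrangian $L$ in the fibre at $\infty$ of its bundle $\EE$, and a trivialization of $\EE(L)$. The isomorphism sends an abelian scheme with a basis of its Tate module to its reduction, its Hodge filtration and the trivialization \eqref{eq:Tate}.

We obtain an $\Sp_{2n}(\Q_p)$-equivariant map of diamonds $\widetilde{U}\rightarrow\mathcal{S}^\circ$. The quotient $U_J=\widetilde{U}/\KK_J$ is \'etale over $U$, hence a smooth rigid variety. It maps to the Siegel variety whose level at $p$ is the stabilizer in $\GSp_{2n}(\Q_p)$ of the $\Lambda_j$ with $j\in J$. This is a morphism of rigid varieties, because smooth rigid varieties embed fully faithfully in diamonds \cite[\S10.2]{SW2}. Over $C$ the target is $X_J^0\times(\Z/N)^\times$, compatibly with change of $J$. Projecting to the first factor gives compatible maps
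$$\varphi_J:U_J\rightarrow(X_J^0)^{\mathrm{an}}.$$
The lattice $T_pB_m$ lifts $u_m$ to a map $T\rightarrow U_{\{0\}}$, whose composite with $\varphi_{\{0\}}$ classifies $B_m$.

The homotopy colimit of the \'etale sheaves $\Q[U_J]$ on $U$ is a bounded complex whose stalks are the cellular chain complex of the building. The building is contractible, so $\colim_J\Mp(U_{J,K})=\Mp(U_K)$ by (R1). We define $\eta$ as the composite
$$\Mp(U_K)=\colim_J\Mp(U_{J,K})\xrightarrow{\ \varphi\ }\spe\mathcal{B}_{0,K}\xrightarrow{\ \spe\rho\ }\spe M(\A_{G_0}[N]_K)=M(\A_{G_0}[N]_\kappa),$$
using (R3) and (R4). By Lemma \ref{lemma:building}, the morphism $\eta\circ u_m$ is induced by the map classifying $A_m\times E^{G_0-g}$. That map is defined on $\TT$ and reduces to $f\circ\Phi^m\circ\pi$, so the assumption follows from (R2).

\begin{assumptionX}
There is a morphism $h:P_K\rightarrow U_K$ such that each $h\circ z_m$ is homotopic to $u_m$.
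\end{assumptionX}

Choose a Lagrangian complement $L_E'$ of $L_E$. On $P$ consider the bundle of symmetric maps $L\oplus L_E\rightarrow L'\oplus L_E'$. It has rank $\binom{n+1}{2}$, and the graphs of its elements are the Lagrangians complementary to $L'\oplus L_E'$. The variety $P$ has dimension $4d$ and is the analytification of an affine scheme over the affinoid $T$. So this bundle is generated by finitely many global sections $\omega_1,\ldots,\omega_l$.

Let $K$ be the completed algebraic closure of the field of rational functions in $x=(x_1,\ldots,x_l)$ over $C$, with the Gauss norm. Then $|K^\times|=p^{\Q}$ and $\delta(K/C)=l$. Define
$$\mathcal{H}:(P\times\mathbb{B})_K\rightarrow\LG(\DD\oplus\DD')|_{T_K},\qquad(y,t)\mapsto\operatorname{graph}\Big(t\sum_ax_a\omega_a(y)\Big).$$
We claim that $\mathcal{H}(y,t)$ is admissible at every geometric point with $t\neq0$.

Admissibility depends only on the underlying point of rank one, with values in some $\Omega\supset K$. Let $C'=C(y,t)$ be the field of definition of its image in $P\times\mathbb{B}$. Then $\delta(C'/C)\leq4d+1$, and so
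$$\delta(C'(x)/C')\geq l-(4d+1).$$
The symmetric map $t\sum x_a\omega_a(y)$ is the image of $x$ under a surjective $C'$-linear map. Writing $L''=\mathcal{H}(y,t)$, we therefore have
$$\delta(C'(x)/C'(L''))\leq l-\binom{n+1}{2}.$$
Subtracting gives $\delta(C'(L'')/C')\geq\binom{n+1}{2}-(4d+1)>\binom{n+1}{2}-c$. The bundle $\EE$ at our point is defined over $C'$, so Lemma \ref{lemma:codimension} proves the claim.

Let $h$ be the restriction of $\mathcal{H}$ to $t=1$. It takes values in $U_K$ by the claim. The map $\mathcal{H}\circ(z_m\times\mathrm{id})$ on $(T\times\mathbb{B})_K$ also takes values in $U_K$: where $t\neq0$ this is the claim, and where $t=0$ the map is $u_m$. It is the required homotopy from $u_m$ to $h\circ z_m$.
\end{proof}

\section{The stable Chow ring}
\label{section:stable}

Theorems \ref{theorem:level} and \ref{theorem:periods} now combine to give the main result at every level.

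\begin{theorem}
\label{theorem:main}
Work over $k=\overline{\FF}_p$. Let $N$ be prime to $p$, and let $g\geq1$ and $G\geq1200g^4$. Then the image of $\HH^{i,j}(\A_G[N])\rightarrow\HH^{i,j}(\A_g[N])$ is $R_g^j$ if $i=2j$, and is zero otherwise. Hence $\varprojlim_g\HH^{i,j}(\A_g[N])$ is the degree $j$ part of $\Q[\lambda_1,\lambda_3,\ldots]$ if $i=2j$, and is zero otherwise.
\end{theorem}

\begin{proof}
By Lemma \ref{lemma:facts}(f), restriction does not depend on $E$, so we may take $E$ supersingular. Let $y\in\HH^{i,j}(\A_G[N])$. Since $G>G_0$, Theorem \ref{theorem:level} shows that the restriction of $y$ to $\A_{G_0}[N]$ comes from a class $y'$ on $\A_{G_0}$.

Choose $N'\in\{3,4\}$ prime to $p$. By Theorem \ref{theorem:periods}, the pullback of $y'$ to $\A_g[N']$ is tautological if $i=2j$ and zero otherwise. Pullback from $\A_g$ to $\A_g[N']$ is injective, so the same holds on $\A_g$, and hence on $\A_g[N]$. Conversely, $\sigma^*\lambda_i=\lambda_i$, so the image contains $R^j_g$.

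Thus every component of a compatible sequence of classes is tautological. The description of the limit follows from van der Geer's computation of $R_g^j$ for $j<g$.
\end{proof}

Since $R_g^*$ injects into cohomology, every homologically trivial cycle on $\A_G[N]$ restricts to zero in $\CH^*(\A_g[N])$. By the Chern character isomorphism, restriction is also zero on $K_m(\A_G[N])\otimes\Q$ for $m>0$ and $N\geq3$. The theorem also classifies the additive characteristic classes of abelian schemes.

\begin{corollary}
Let $j\geq1$. Suppose that to each principally polarized abelian scheme $A$ over a smooth $k$-variety $S$ there is attached a class $\chi(A)\in\CH^j(S)$, compatibly with base change, and that $\chi(A\times B)=\chi(A)+\chi(B)$. Then $\chi$ is a rational multiple of $\mathrm{ch}_j(\mathbb{E})$.
\end{corollary}

\begin{proof}
Fix $N\geq3$ prime to $p$. A constant family has $\chi=0$, so the universal families define an element of $\varprojlim_g\CH^j(\A_g[N])$. By Theorem \ref{theorem:main} this is a polynomial in the $\lambda_i$. The same polynomial computes $\chi$ on every family, since level structures exist on a finite \'etale cover. The ring $R_g^*\otimes R_g^*$ injects into the cohomology of $\A_g[N]\times\A_g[N]$, so additivity says that the polynomial is primitive in $\Q[\mathrm{ch}_1,\mathrm{ch}_3,\ldots]$. The primitive elements are the linear ones.
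\end{proof}

Finally, we apply relation \eqref{eq:relation} to ordinary cohomology. The statement below is Borel's, and only the proof is new. It shows that the stable cohomology itself, and not only its independence of the level, can be obtained without his analytic methods.

\begin{corollary}[Borel]
\label{corollary:Borel}
For every $N$, the ring $\HH^*(\Sp_{2g}(\Z,N\Z);\Q)$ agrees with $\Q[\lambda_1,\lambda_3,\ldots]$ in a range of degrees that tends to infinity with $g$.
\end{corollary}

\begin{proof}
By Cohen's Borel stability theorem \cite{Cohen} we may take $N=3$. By his homological stability theorem, it suffices to show that restrictions from $\A_{G_0}[3]$ to $\A_g[3]$ are tautological. Choose $p\neq3$ and a prime $\ell\neq p$. The compactifications of \cite{FC} allow us to replace singular cohomology by $\ell$-adic cohomology over $\kappa$.

Let $y\in\HH^i(\A_{G_0}[3]_\kappa,\Q_\ell)$ have restriction $x$, and define the $\beta_a$ as in the proof of Theorem \ref{theorem:criterion}. The $\ell$-adic realization of \eqref{eq:relation} gives $(\Phi^m)^*x=\sum_aq^{ma}\beta_a$ for all $m\geq0$. Hence $x=\sum_a\beta_a$ and $\Phi^*\beta_a=q^a\beta_a$. The coefficients of $\beta_a$ lie in $\HH^{i-2a}$, so $\beta_a=0$ for $2a>i$. The group $\HH^i$ of a smooth variety has weights at least $i$ \cite{Deligne}, so $\beta_a=0$ for $2a<i$. The only remaining term has coefficients in $\HH^0$, and so $x$ is tautological.
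\end{proof}

\end{document}
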